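\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem*{notation}{\textbf{Notation}}

\title[Ergodicity of partially hyperbolic endomorphisms]{A Short Proof of Ergodicity for Partially Hyperbolic Endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short, self-contained proof that essentially accessible, center bunched, volume-preserving partially hyperbolic endomorphisms of class $C^2$ are ergodic. The Jacobian need not be constant.
\end{abstract}

\maketitle

\section{Introduction}

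Most proofs of ergodicity in smooth dynamics descend from Hopf's argument for geodesic flows \cite{Hopf}. Anosov extended it to uniformly hyperbolic systems by establishing the absolute continuity of their invariant foliations \cite{Anosov}, and Brin and Pesin carried it to a first class of partially hyperbolic systems \cite{BP}. Grayson, Pugh, and Shub then introduced the thin neighbourhoods now called juliennes \cite{GPS}, and Pugh and Shub conjectured that essential accessibility always implies ergodicity \cite{PS}. Burns and Wilkinson proved this for center bunched diffeomorphisms \cite{BW}; see also \cite{RHRHU} for the case of one-dimensional center.

For a non-invertible map, the unstable direction at a point depends on the choice of a past \cite{MP,Prz}. Accessibility in this setting was studied by He \cite{He}, and Micena and Ures proved ergodicity for certain skew products \cite{MU}. Hammerlindl and Tyler extended the theorem of Burns and Wilkinson to endomorphisms with constant Jacobian \cite{HT}. Their proof reruns the argument of \cite{BW} in the space of orbits, with juliennes that also extend along the Cantor set of pasts.

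In this paper, we give a direct proof of their theorem. It makes no use of the assumption on the Jacobian, so we state the result without it. The terms are defined below.

\begin{theo}[Main]\label{main}
Every essentially accessible, center bunched, partially hyperbolic $C^2$ endomorphism which preserves volume is ergodic.
\end{theo}

This contains the main theorem of \cite{HT} and, in degree one, the ergodicity theorem of \cite{BW}. We use no result from either paper. In particular, the proof needs no fake foliations, no absolute continuity or smoothness of holonomies, and no measure on the space of orbits. Its tools are a graph transform, bounded distortion, Fubini's theorem, and the Lebesgue density theorem.

\medskip

Let $M$ be a closed Riemannian manifold and $\mu$ a probability measure given by a smooth volume. An \emph{endomorphism} is a local diffeomorphism $f$ of $M$ onto itself, and it \emph{preserves volume} if $f_*\mu=\mu$. Its \emph{space of orbits} is the compact set
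\[
M_f=\{(x_k)_{k\in\Z}\in M^\Z : f(x_k)=x_{k+1}\}.
\]
For an invertible linear map $L$, write $m(L)=\|L^{-1}\|^{-1}$ for the conorm.

We call $f$ \emph{partially hyperbolic} if there is a $Df$-invariant splitting $T_{x_0}M=E^s\oplus E^c\oplus E^u$, depending continuously on the orbit $(x_k)\in M_f$, such that for some metric the restrictions $\Lambda^*=Df|_{E^*}$ satisfy
\begin{equation}\label{ph}
\|\Lambda^s\|<\min\{1,m(\Lambda^c)\}
\quad\text{and}\quad
m(\Lambda^u)>\max\{1,\|\Lambda^c\|\}
\end{equation}
at every orbit. It is \emph{center bunched} if in addition
\begin{equation}\label{cb}
\|\Lambda^s\|<\frac{m(\Lambda^c)}{\|\Lambda^c\|}
\quad\text{and}\quad
m(\Lambda^u)>\frac{\|\Lambda^c\|}{m(\Lambda^c)}.
\end{equation}
The definitions in \cite{BW,HT} use auxiliary functions bounding these norms and conorms, and they immediately imply \eqref{ph} and \eqref{cb}.

We allow trivial bundles, and so include the weakly partially hyperbolic case $E^s=0$. On a trivial stable or unstable space, a linear map has norm $0$ and conorm $\infty$. On a trivial center space, we set both equal to $1$.

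\subsection{Accessibility}
Each point of $M$ has a stable manifold, and it has one unstable manifold for each orbit through it. Two points are in the same \emph{accessibility class} if they are the ends of a finite sequence in which consecutive points share a stable or an unstable manifold. The map is \emph{essentially accessible} if every measurable union of accessibility classes has measure zero or one.

All we need about these manifolds is that they are connected and tangent to the bundles. Precisely, two points of a stable manifold are joined by a $C^1$ curve tangent to $E^s$. Two points of an unstable manifold are joined by a $C^1$ curve which lifts to a path in $M_f$ and is tangent to $E^u$ along this path.

\subsection{Proof outline}
Let $A$ be an invariant set, and let $x$ and $y$ be nearby points on a stable or unstable manifold. We show, in suitable coordinates, that
\[
\mu(A\cap B(x,r))\le C\,\mu(A\cap B(y,27r))
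\]
for small $r$. It follows that the points where $A$ has density zero form a union of accessibility classes.

Suppose that the manifold is a stable one. We move the mass of $A$ three times. It goes first along unstable discs, from the ball at $x$ into a Bowen ball at $x$. It goes next along stable discs, into a Bowen ball at $y$. Finally it goes along unstable discs again, into the ball at $y$.

This scheme and the choice of scales are due to Burns and Wilkinson \cite{BW}, building on \cite{GPS,PS}, and our Bowen balls play the role of their juliennes. The proof becomes short because of two changes.

First, the discs need not lie in invariant manifolds. We take flat discs at a distant time and transport them to time zero (Proposition \ref{transport}). They carry smooth conditional measures, and they are so small at the distant time that $A$ can be replaced by a compact subset and an open superset. This one step replaces the Birkhoff theorem and absolute continuity. It involves only finite orbit segments, so it works equally in both directions of time, and the stable and unstable cases have a single proof.

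Second, the Bowen balls are defined by inequalities alone, with no reference to center manifolds. Two of them can be compared by estimating one second difference (Lemma \ref{middle}). This replaces the fake foliations of \cite{BW} and the regularity theorem for holonomies \cite{PSW}.

Several ingredients are classical. Section \ref{sec:graphs} is the Hadamard graph transform together with the distortion estimate behind the Bowen--Ruelle volume lemma \cite{BR}. Iterating smooth discs to approximate invariant foliations and their measures is a standard device; see \cite{Anosov,PeS}. Coud\`ene gave a Hopf argument without Birkhoff averages \cite{Cou}, and Brown \cite{Brown} and Saghin \cite{Saghin} gave direct estimates for holonomies under bunching conditions.

\section{Local structure along orbits}\label{sec:charts}

Let $f$ be as in Theorem \ref{main}. In this section, we build charts in which $f$ is almost block diagonal. They depend only on a point of $M$, and not on its past.

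Write $\R^d=\R^s\times\R^c\times\R^u$, where the factors have the dimensions of the three bundles. We use the norm $|v|=\max\{|v^s|,|v^c|,|v^u|\}$, with Euclidean norms on the factors, and we write $v^{sc}=(v^s,v^c)$ and $v^{cu}=(v^c,v^u)$. The closed ball is $B(p,r)$, and its projections to $\R^s$ and $\R^u$ are $B^s(p,r)$ and $B^u(p,r)$. Put $\BB=B(0,4)$.

\begin{lemma}\label{charts}
After replacing $f$ by an iterate, there are $0<\eps\le 1/20$ and smooth, uniformly bi-Lipschitz charts $\chi_x$ from a ball in $\R^d$ to $M$, with $\chi_x(0)=x$ for each $x\in M$, such that the following holds.

Suppose that $f(\chi_xB(0,1))$ meets $\chi_{x'}B(0,1)$. Then $F=\chi_{x'}^{-1}\circ f\circ\chi_x$ is a diffeomorphism whose domain and range contain $\BB$, and there is a block diagonal map $L=L^s\oplus L^c\oplus L^u$, depending only on $x$ and $x'$, with these properties.
\begin{enumerate}[label={\upshape(\roman*)}]
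\item\label{rates} \textnormal{Bunching.}
\[
16\,\|L^s\|\max\{1,\|L^c\|\}\le m(L^c),
\qquad
m(L^u)\ge 16\,\|L^c\|\max\{1,m(L^c)^{-1}\}.
\]
\item\label{linear} \textnormal{Almost linearity.} We have $m(L^{\pm1})\ge 20\eps$. On $\BB$, the derivative $DF^{\pm1}$ is $\eps$-Lipschitz and $\|DF^{\pm1}-L^{\pm1}\|\le\eps$.
\item\label{contract} \textnormal{Contraction.} At points of $\BB$, we have $|DFv|\le2\|L^s\|\,|v|$ if $v$ lies in $E^s$, and $|DF^{-1}v|\le2\|(L^u)^{-1}\|\,|v|$ if $v$ lies in $E^u$ for some orbit through the point.
\end{enumerate}
\end{lemma}

\begin{proof}
The spaces $E^s$ and $E^s\oplus E^c$ depend only on $x_0$. Indeed, suppose that two orbits through $x_0$ gave distinct spaces $E$ and $E'$, and take $v\in E\setminus E'$ and $v'\in E'\setminus E$. By \eqref{ph}, the ratio $\|Df^nv\|/\|Df^nv'\|$ would tend both to $0$ and to $\infty$. As $M_f\to M$ is a quotient map, we obtain continuous bundles on $M$.

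Let $TM=G^s\oplus G^c\oplus G^u$ be the orthogonal splitting, for a smooth metric, with $G^s=E^s$ and $G^s\oplus G^c=E^s\oplus E^c$. In this splitting $Df$ is block triangular. The orthogonal projections $E^*\to G^*$ are isomorphisms, uniformly bounded along with their inverses, and they conjugate the maps $\Lambda^*$ to the diagonal blocks. By compactness, \eqref{ph} and \eqref{cb} hold with a uniform margin. Hence the diagonal blocks of a high iterate satisfy \ref{rates}. Replace $f$ by this iterate, and choose $\eps\le1/20$ so that the blocks and their inverses have conorm at least $20\eps$.

For $T\ge1$, let $I_x\colon\R^d\to T_xM$ map $\R^s,\R^c,\R^u$ onto $G^s,G^c,G^u$ by similarities of ratios $T^2,T,1$. The norms and conorms of the diagonal blocks of
\[
X_x=I_{f(x)}^{-1}\circ D_xf\circ I_x
\]
do not depend on $T$, while the off-diagonal blocks of $X_x^{\pm1}$ are $O(1/T)$. Moreover, $I_x^{-1}E^s=\R^s$, and each $I_x^{-1}E^u$ is a graph over $\R^u$ of slope $O(1/T)$.

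Set $\chi_x(v)=\exp_x(\delta I_xv)$. For fixed $T$, as $\delta\to0$, the maps $F^{\pm1}$ are defined on arbitrarily large balls and their second derivatives on $\BB$ are $O(\delta)$. Since the bundles $G^*$ are uniformly continuous and $x'$ is $O(\delta)$-close to $f(x)$, there is a block diagonal isometry $S$, depending on $x$ and $x'$, such that $DF-SX_x\to0$ uniformly on $\BB$. Let $L$ be the block diagonal part of $SX_x$. Then \ref{rates} holds. Taking $T$ large and then $\delta$ small gives \ref{linear}. It also gives \ref{contract}, because it brings $E^s$ and $E^u$ as close to $\R^s$ and $\R^u$ as we like throughout $\BB$.
\end{proof}

An iterate of $f$ has the same stable and unstable manifolds, and its ergodicity implies that of $f$. We therefore assume from now on that Lemma \ref{charts} holds for $f$ itself.

A \emph{forward chain} is a sequence $\chi_0,\dots,\chi_n$ of these charts in which each consecutive pair satisfies the hypothesis of the lemma. It comes with maps $F_k$ and $L_k$ going from chart $k$ to chart $k+1$. Read in the opposite order, it is a \emph{backward chain}, whose maps are the inverses, again renamed $F_k$ and $L_k$.

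\emph{Whenever we reverse a chain, we exchange the names of the factors $\R^s$ and $\R^u$.} Properties \ref{rates} and \ref{linear} are unchanged by this, so all of our statements about chains apply to both kinds. A single chart may be regarded as a chain of either kind.

A \emph{trajectory} of a chain is a sequence $z_0,\dots,z_n$ in $\BB$ with $z_{k+1}=F_k(z_k)$. If a point $z$ of chart $0$ has a trajectory, we denote it by $z_k$. Define
\[
\nu_k=\prod_{j<k}2\|L^s_j\|,\qquad
\beta_k=\prod_{j<k}\tfrac12m(L^c_j),\qquad
\rho_k=\prod_{j<k}2\max\{1,\|L^c_j\|\}.
\]
By \ref{rates},
\begin{equation}\label{cocycles}
\nu_k\le8^{-k},\qquad \beta_k\le\rho_k,\qquad \nu_k\rho_k\le2^{-k}\beta_k.
\end{equation}

\begin{notation}
The letter $C$ denotes constants depending only on $f$, $\mu$, and the family of charts. In particular, they do not depend on the length of a chain. We write $a\asymp b$ for $a/C\le b\le Ca$. In every chart, the density of $\mu$ is $\asymp1$. Jacobians are taken in absolute value.
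\end{notation}

\section{Graphs and distortion}\label{sec:graphs}

A \emph{$u$-graph} is the graph of a $C^1$ map $h$ from a closed ball in $\R^u$ to $\R^s\times\R^c$ with $\|Dh\|\le1/2$. It \emph{crosses} $B(p,r)$ if it is defined over $B^u(p,r)$ and contained in $B(p,r)$. For a subset $Y$ of a $u$-graph, $\vol(Y)$ is the Lebesgue measure of its projection to $\R^u$. We define \emph{$s$-graphs} symmetrically. A graph of dimension zero is a point, with counting measure.

\begin{lemma}\label{graph}
Let $p_0,\dots,p_n$ be a trajectory in $B(0,1)$, and let $r_k\in(0,2]$ satisfy
\[
2\max\{1,\|L_k^c\|\}\le r_{k+1}/r_k\le\tfrac12m(L^u_k).
\]
If a $u$-graph $D$ crosses $B(p_0,r_0)$, then $z\mapsto z_n$ maps the set
\[
\{z\in D: |z_k-p_k|\le r_k\text{ for }0\le k\le n\}
\]
diffeomorphically onto a $u$-graph crossing $B(p_n,r_n)$.
\end{lemma}

\begin{proof}
By induction, it suffices to treat $n=1$. Translate $p_0$ and $p_1$ to the origin, and write $F_0=L+R$, where $R(0)=0$ and $R$ is $\eps$-Lipschitz. Put $a=\max\{1,\|L^c\|\}$, so that $\|L^s\oplus L^c\|\le a$ and $m(L^u)\ge16a$.

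Let $D$ be the graph of $h$. For $\eta\in B^u(0,r_1)$, the map
\[
\xi\mapsto(L^u)^{-1}\big(\eta-R^u(h(\xi),\xi)\big)
\]
is a contraction of $B^u(0,r_0)$ into itself. So exactly one point of $F_0(D)$ has $u$-coordinate $\eta$. Its $sc$-coordinate has norm at most $(a+\eps)r_0\le r_1$. Finally, $DF_0$ takes a plane of slope at most $1/2$ over $\R^u$ to a plane of slope at most $(a/2+\eps)/(16a-\eps)\le1/2$. The inverse function theorem completes the proof.
\end{proof}

\begin{lemma}\label{distortion}
Let $z$ and $z'$ have trajectories with $\sum_{k=0}^n|z_k-z_k'|\le5$. Then the Jacobians of the map $z\mapsto z_n$ at $z$ and $z'$ agree up to a factor $C$. So do the Jacobians of $z^u\mapsto z_n^u$, computed along any $u$-graphs through $z$ and $z'$.
\end{lemma}

\begin{proof}
The first claim holds because $\log|\det DF_k|$ is $C$-Lipschitz.

For the second, write $DF_k=(X_{ij})$ in blocks with respect to $(\R^s\times\R^c)\times\R^u$. It sends the graph of a linear map $H$ with $\|H\|\le1/2$ to the graph of
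\[
\Gamma(H)=(X_{11}H+X_{12})(X_{21}H+X_{22})^{-1},
\]
and we saw above that $\|\Gamma(H)\|\le1/2$. The identity
\[
\Gamma(H)-\Gamma(H')=\big(X_{11}-\Gamma(H')X_{21}\big)(H-H')(X_{21}H+X_{22})^{-1}
\]
shows that $\Gamma$ has Lipschitz constant at most $(a+2\eps)/(16a-2\eps)\le1/2$, with $a$ as in the previous proof. Also, $\Gamma$ is $C$-Lipschitz in the base point.

Let $H_k$ and $H'_k$ describe the $k$-th images of the two tangent planes. Then
\[
\|H_{k+1}-H'_{k+1}\|\le\tfrac12\|H_k-H'_k\|+C|z_k-z'_k|,
\]
and so $\sum_k\|H_k-H_k'\|\le C$. The logarithm of the Jacobian at $z$ is the sum of the terms $\log|\det(X_{21}H_k+X_{22})|$, each of which is a $C$-Lipschitz function of $(z_k,H_k)$. The claim follows.
\end{proof}

\section{Proving the main theorem}\label{sec:main}

Here we state the comparison of balls and deduce Theorem \ref{main} from it. The comparison is proved in the two remaining sections.

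Fix a Borel set $A\subset M$ with $f^{-1}(A)=A$. Given a chain and a Borel set $P\subset\BB$, write
\[
\mu_A(P)=\mu(A\cap\chi_0(P)).
\]

\begin{theo}[Comparison]\label{compare}
Let $x_0,x_1,\dots$ be a forward or backward orbit of $f$, and consider the infinite chain $\chi_k=\chi_{x_k}$. Suppose that $y$ has a trajectory with $|y_k|\le\nu_k/2$ for all $k\ge0$. Then for all sufficiently small $r>0$,
\[
\mu_A(B(0,r))\le C\,\mu_A(B(y,27r)).
\]
\end{theo}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Z$ be the set of points at which $A$ has density zero. This condition may be tested with the balls of any chart. By the Lebesgue density theorem, $Z$ equals $M\setminus A$ up to a null set.

Let $\gamma$ be a $C^1$ curve from $x$ to $x'$ in a stable or unstable manifold, with length at most $1/2$ in the chart $\chi_x$. In the stable case, form the chain along the forward orbit of $x$. In the unstable case, form the chain along the backward orbit of $x$ given by the lift of $\gamma$ to $M_f$. By Lemma \ref{charts}\ref{contract} and induction, the $k$-th image of $\gamma$ starts at the origin of $\chi_k$, is tangent to the bundle in question, and has length at most $\nu_k/2$. Thus Theorem \ref{compare} applies to $y=\chi_x^{-1}(x')$, and it shows that $x'\in Z$ implies $x\in Z$.

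Any two points in an accessibility class are joined, in either order, by finitely many such curves. Therefore $Z$ is a union of accessibility classes. By essential accessibility, $\mu(Z)$ is zero or one, and hence so is $\mu(A)$.
\end{proof}

\section{Measures along discs}\label{sec:transport}

We now prove our form of the Hopf argument. Fix a chain $\chi_0,\dots,\chi_n$ with $n\ge0$. A \emph{stable disc} is an $s$-graph $D$ over $B^s(0,1)$ whose points have trajectories satisfying
\[
|z_k-z'_k|\le4\nu_k\qquad\text{for all }z,z'\in D\text{ and }0\le k\le n.
\]

\begin{prop}\label{transport}
Let $P$ and $Q$ be Borel sets of points whose trajectories satisfy $\sum_{k=0}^n|z_k|\le1$. Suppose that $\kappa>0$ and that
\[
\vol(D\cap P)\le\kappa\vol(D\cap Q)
\]
for every stable disc $D$. Then $\mu_A(P)\le C\kappa\,\mu_A(Q)$.
\end{prop}

\begin{proof}
If $\R^s$ is trivial, the discs are points and the claim is immediate. Assume that it is not.

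\smallskip
\emph{Step 1: orbit segments.}
For $N>n$, let $\Sigma$ be the set of orbit segments $w=(w_0,\dots,w_N)$ in $M$ which run in the direction of the chain. That is, $w_{k+1}=f(w_k)$ for a forward chain and $w_k=f(w_{k+1})$ for a backward chain. Identify $\Sigma$ with $(M,\mu)$ by means of $w_0$ in the first case and $w_N$ in the second. Every coordinate $w_k\colon\Sigma\to M$ is then an iterate of $f$, and so is a measure-preserving local diffeomorphism.

Let $\widehat P$ be the set of segments which begin with $\chi_0(z_0),\dots,\chi_n(z_n)$ for some $z\in P$, and put
\[
\alpha_P=\mu(\widehat P\cap\{w_N\in A\}).
\]
Define $\widehat Q$ and $\alpha_Q$ likewise. Since $A$ is invariant, $\alpha_P=\mu_A(P)$ for a forward chain, and
\[
\alpha_P=\mu\big(A\cap\{\chi_n(z_n):z\in P\}\big)
\]
for a backward chain. In particular, $\alpha_P$ and $\alpha_Q$ do not depend on $N$. The map $z\mapsto z_n$ is injective and preserves membership of $A$, and by Lemma \ref{distortion} its Jacobian on $P\cup Q$ is constant up to a factor $C$. In both cases, it therefore suffices to prove that $\alpha_P\le C\kappa\,\alpha_Q$.

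\smallskip
\emph{Step 2: reduction to level sets.}
Fix, once and for all, finitely many of our charts whose unit balls cover $M$. Given $\eta>0$, choose a compact set $K$ and an open set $U$ with $K\subset A\subset U$ and $\mu(U\setminus K)<\eta$. We will show, for each of these charts $\chi$ and all large $N$, that
\begin{equation}\label{goal}
\mu\big(\widehat P\cap\{w_N\in K\cap\chi B(0,1)\}\big)\le C\kappa\,\mu\big(\widehat Q\cap\{w_N\in U\}\big).
\end{equation}
Since $w_N$ preserves measure, summing over the charts gives $\alpha_P-\eta\le C\kappa(\alpha_Q+\eta)$. Letting $\eta\to0$ then proves the proposition.

On the open subset of $\Sigma$ where $w_N\in\chi(\operatorname{int}\BB)$, use the local coordinates
\[
(\xi,\zeta)=\chi^{-1}(w_N)\in\R^s\times(\R^c\times\R^u),
\]
and write $\mu=\varphi\,d\xi\,d\zeta$. Each level set $\Sigma_\zeta$ of $\zeta$ is a manifold carrying the measure $\mu_\zeta=\varphi\,d\xi$. By Fubini's theorem, it is enough to prove \eqref{goal} with $\mu_\zeta$ in place of $\mu$.

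\smallskip
\emph{Step 3: covering by discs.}
Let $w\in\Sigma_\zeta$ belong to the set on the left of \eqref{goal}. Extend the chain by $\chi_k=\chi_{w_k}$ for $n<k<N$ and $\chi_N=\chi$. In these charts, $w$ is a trajectory $p_0,\dots,p_N$ in $B(0,1)$.

Apply Lemma \ref{graph} to the reverse of the extended chain, with radius $2\nu_k$ in chart $k$, starting from the flat graph $B^s(p_N,2\nu_N)\times\{\zeta\}$. These radii are allowed, since $\nu_k/\nu_{k+1}=\frac12m((L^s_k)^{-1})$. We obtain an $s$-graph through $p_0$ which crosses $B(p_0,2)$ and whose points satisfy
\[
|z_k-p_k|\le2\nu_k\quad(0\le k\le N)
\qquad\text{and}\qquad z_N^{cu}=\zeta.
\]
Its part $D$ over $B^s(0,1)$ is a stable disc for the original chain. The trajectories of the points of $D$ form a disc $\widehat D\subset\Sigma_\zeta$ containing $w$. These discs have three properties.

\begin{enumerate}[label=(\alph*)]
\item \emph{For large $N$, depending only on $K$ and $U$, we have $\widehat D\subset\{w_N\in U\}$.} This holds because $\chi(p_N)\in K$ and $|z_N-p_N|\le2\cdot8^{-N}$.

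\item \emph{Two such discs in $\Sigma_\zeta$ are equal or disjoint.} Each is the image of a continuous right inverse, defined on $B^s(0,1)$, of the map $w\mapsto(\chi_0^{-1}w_0)^s$. On $\Sigma_\zeta$, this map is a local diffeomorphism at each point of the disc. Two such right inverses therefore agree on an open and closed subset of the ball.

\item \emph{Up to a factor $C$, the measure $\mu_\zeta$ on $\widehat D$ is a constant multiple of $\vol$ on $D$.} Indeed, $\varphi\asymp1$ for a backward chain, and $\varphi$ is comparable to the Jacobian of $z_N\mapsto z_0$ for a forward chain. Any two points of $D$ satisfy $\sum_{k\le N}|z_k-z_k'|\le4\sum 8^{-k}<5$. By Lemma \ref{distortion} for the reversed chain, both $\varphi$ and the Jacobian of $\xi\mapsto z_0^s$ are constant on $\widehat D$ up to a factor $C$.
\end{enumerate}

The sets $\widehat D\cap\widehat P$ and $\widehat D\cap\widehat Q$ correspond to $D\cap P$ and $D\cap Q$. So (c) and the hypothesis give
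\[
\mu_\zeta(\widehat D\cap\widehat P)\le C\kappa\,\mu_\zeta(\widehat D\cap\widehat Q).
\]
By (b), the distinct discs in $\Sigma_\zeta$ are disjoint, and there are countably many because each has interior. They cover the part of $\Sigma_\zeta$ on the left of \eqref{goal}. Summing over them and using (a) gives \eqref{goal} for $\mu_\zeta$.
\end{proof}

\section{Stable and unstable saturation}\label{sec:saturation}

It remains to prove Theorem \ref{compare}. Take the chain and the point $y$ as in its statement, and note that $F_k(0)=0$. We may assume that $\R^s$ is non-trivial, as otherwise $y=0$.

Given a small $r>0$, let $n$ be the least integer such that
\begin{equation}\label{time}
\nu_n\le r\beta_n,
\end{equation}
and truncate the chain at $n$. This integer exists by \eqref{cocycles}, and it tends to infinity as $r\to0$. By minimality and \eqref{cocycles},
\[
\sum_{k=0}^nr\rho_k\le2r\rho_n\le Cr\rho_{n-1}\le C\,\frac{\nu_{n-1}\rho_{n-1}}{\beta_{n-1}}\le C2^{-n}.
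\]

For $p\in\{0,y\}$ and $0<t\le27r$, define the Bowen ball
\[
J(p,t)=\{z:|z_k-p_k|\le t\rho_k\text{ for }0\le k\le n\}\subset B(p,t).
\]
Since $\sum|y_k|\le4/7$, we may take $r$ so small that $B(p,t)\subset B(0,1)$ and every $z\in J(p,t)$ satisfies $\sum_{k=0}^n|z_k|\le1$.

We first pass between balls and Bowen balls. Let $j$ be the Jacobian at the origin of $z^u\mapsto z_n^u$ along $\R^u$, and put $\theta=\rho_n^{\dim\R^u}/j$.

\begin{lemma}\label{ends}
For $p\in\{0,y\}$ and $0<t\le9r$,
\[
\theta\,\mu_A(B(p,t))\le C\mu_A(J(p,3t))
\quad\text{and}\quad
\mu_A(J(p,t))\le C\theta\,\mu_A(B(p,3t)).
\]
\end{lemma}

\begin{proof}
Let $D$ be a $u$-graph over $B^u(0,1)$ which meets $B(p,t)$. As its slope is at most $1/2$, its part over $B^u(p,3t)$ crosses $B(p,3t)$. By Lemma \ref{graph} with $r_k=3t\rho_k$, the map $z\mapsto z_n^u$ takes $D\cap J(p,3t)$ diffeomorphically onto a ball of radius $3t\rho_n$. By Lemma \ref{distortion}, its Jacobian in the coordinate $z^u$ is $\asymp j$. Hence
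\[
\vol(D\cap J(p,3t))\asymp\theta\vol(D\cap B(p,3t)).
\]
It follows that every $u$-graph $D$ over $B^u(0,1)$ satisfies
\begin{align*}
\theta\vol(D\cap B(p,t))&\le C\vol(D\cap J(p,3t)),\\
\vol(D\cap J(p,t))&\le C\theta\vol(D\cap B(p,3t)),
\end{align*}
since both left sides vanish if $D$ misses $B(p,t)$.

Now regard the single chart $\chi_0$ as a chain running in the opposite direction. Its stable discs are $u$-graphs over $B^u(0,1)$, so Proposition \ref{transport} gives both inequalities.
\end{proof}

The next lemma moves the Bowen ball from $0$ to $y$. The idea is that, for a point $z$ of $J(0,3r)$, the stable disc through $z$ passes close to $y+z$, and its trajectories stay close to $y_k+z_k$ up to time $n$.

\begin{lemma}\label{middle}
We have $\mu_A(J(0,3r))\le C\mu_A(J(y,9r))$.
\end{lemma}

\begin{proof}
Let $D$ be a stable disc containing a point $z\in J(0,3r)$. We claim that every $z'\in D$ with $|(z'-y)^s|\le3r$ lies in $J(y,9r)$. Given this,
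\[
\vol(D\cap J(0,3r))\le\vol B^s(0,3r)=\vol B^s(y,3r)\le\vol(D\cap J(y,9r)),
\]
and Proposition \ref{transport} applies with $\kappa=1$.

To prove the claim, put $v_k=z'_k-y_k-z_k$. By the choice of $z'$ and by \eqref{time},
\begin{equation}\label{boundary}
|v_0^s|\le6r
\qquad\text{and}\qquad
|v_n|\le|z_n'-z_n|+|y_n|\le5\nu_n\le6r\beta_n.
\end{equation}
For $0\le k<n$, we have
\begin{align*}
v_{k+1}-L_kv_k={}&\big[F_k(z'_k)-F_k(y_k+z_k)-L_kv_k\big]\\
&+\big[F_k(y_k+z_k)-F_k(y_k)-F_k(z_k)\big].
\end{align*}
By Lemma \ref{charts}\ref{linear}, the first bracket has norm at most $\eps|v_k|$. Since $F_k(0)=0$, the second equals
\[
\int_0^1\big(DF_k(y_k+\tau z_k)-DF_k(\tau z_k)\big)z_k\,d\tau.
\]
Its norm is at most $\eps|y_k||z_k|\le\frac32\eps r\nu_k\rho_k\le2\eps r\beta_k$, where the last step is center bunching in the form \eqref{cocycles}.

Let $W=\max_{0\le k\le n}|v_k|/\beta_k$, and suppose that $W>6r$. As $m(L^c_k)\ge20\eps$, the estimates above give
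\[
|v_{k+1}-L_kv_k|\le2\eps W\beta_k\le\tfrac15W\beta_{k+1}
\qquad(0\le k<n).
\]
Choose an index $i$ with $|v_i|=W\beta_i$. If $|v_i|=|v_i^s|$, then $i>0$ by \eqref{boundary}, and
\[
W\beta_i\le\|L^s_{i-1}\|W\beta_{i-1}+\tfrac15W\beta_i\le\big(\tfrac18+\tfrac15\big)W\beta_i.
\]
Otherwise $|v_i|=|v_i^{cu}|$. Then $i<n$ by \eqref{boundary}, and since $m(L^u_i)\ge m(L^c_i)$,
\[
W\beta_{i+1}\ge|v_{i+1}^{cu}|\ge m(L^c_i)W\beta_i-\tfrac15W\beta_{i+1}=\tfrac95W\beta_{i+1}.
\]
Both cases are impossible, so $W\le6r$. Therefore
\[
|z_k'-y_k|\le|z_k|+|v_k|\le3r\rho_k+6r\beta_k\le9r\rho_k
\]
for $0\le k\le n$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compare}]
By Lemma \ref{ends}, Lemma \ref{middle}, and Lemma \ref{ends} again,
\[
\theta\,\mu_A(B(0,r))\le C\mu_A(J(0,3r))\le C\mu_A(J(y,9r))\le C\theta\,\mu_A(B(y,27r)).
\]
Dividing by $\theta$ gives the result.
\end{proof}

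\end{document}
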